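\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathrm N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
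\newcommand{\fC}{\mathfrak C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bc}{\mathbf c}
\newcommand{\bX}{\mathbf X}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\subjclass[2020]{11F67, 11G15, 11G18}
\title[A positive proportion of Hecke $L$-values modulo $p$]{Non-vanishing of Hecke $L$-values modulo $p$ for a positive proportion of anticyclotomic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Hecke $L$-values of a $p$-ordinary CM field along an anticyclotomic tower of arbitrary rank in which some prime of degree one ramifies. We prove that a positive proportion of them, ordered by conductor, are $p$-adic units. This is deduced from a Washington theorem for CM fields in which the exceptional conductors are bounded by a fixed power of the conductor of the character being twisted. The main ingredient is a zero estimate, with polynomial bounds, for unipotent Hecke orbits on products of Hilbert modular varieties in characteristic $p$.
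\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This article is concerned with how often an anticyclotomic twist of a Hecke $L$-value is a $p$-adic unit. Let $\cK$ be a CM field, $\cF$ its maximal real subfield, $d=[\cF:\Q]$, and $c$ the complex conjugation. Fix a prime $p$ and embeddings of $\bar\Q$ into $\C$ and $\C_p$, and let $\fm$ be the resulting prime of $\bar\Z$. Let $\Sigma$ be a CM type of $\cK$. We always assume:
\begin{align}
\tag{unr}&\text{$p$ is odd and unramified in $\cF$;}\\
\tag{ord}&\text{$\Sigma$ is $p$-ordinary.}
\end{align}
Let $\chi$ be a Hecke character of $\cK$ with conductor $\fC$ and infinity type $k\Sigma+\kappa(1-c)$, where $k\geq1$ and $\kappa\in\Z_{\geq0}[\Sigma]$. With $\Omega_\infty$ the CM period of a N\'eron differential, put
\[L^\alg(\chi)=\frac{\pi^\kappa\,\Gamma_\Sigma(k\Sigma+\kappa)\,L(0,\chi)}{\Omega_\infty^{k\Sigma+2\kappa}}\in\bar\Q.\]

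For a finite set $S$ of primes of $\cF$, let $\Gamma_S^-$ be the limit of the ring class groups of $\cK$ with conductor supported in $S$, taken modulo its finite torsion subgroup. For instance, $\Gamma_S^-\simeq\Z_\ell^d$ when $S$ is the set of all primes above $\ell$. Let $\fX_S^-$ be the group of characters of finite order of $\Gamma_S^-$. Each $\nu\in\fX_S^-$ has a conductor $\ff(\nu)$, which is an ideal of $\cF$. A prime $\fl\mid\ell$ of $\cF$ has \emph{degree one} if $\cF_\fl=\Q_\ell$.

By analogy with Washington's theorem on Dirichlet $L$-values \cite{Was,Sin}, one expects $L^\alg(\chi\nu)$ to be a unit for most $\nu\in\fX^-_S$, unless a local factor or a root number forbids it. Hida \cite{Hid04a,Hid07} introduced a method for this problem based on the Zariski density of CM points modulo $p$, and Hsieh \cite{Hsi} extended it to conductors divisible by non-split primes. Finis \cite{Fin} treated self-dual characters of imaginary quadratic fields with theta functions. Venkatesh later found a gap in the density argument. The repaired argument \cite{Hid} gives a Zariski dense set of good twists, and this is also the form of the general results of He \cite{He}. For self-dual $\chi$ and a single prime of degree one, the finiteness of the set of exceptions was proved by Burungale, He, Kobayashi and Ota \cite{BHKO} for $\cF=\Q$ and by Burungale, He, Tian and Ye \cite{BHTY} in general, using Ratner's theorems.

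In a tower of rank greater than one a Zariski dense set may have density zero. To our knowledge no positive proportion has been obtained for the $\Z_\ell^d$-tower with $d>1$. We obtain one here, under the hypotheses of \cite[Theorems A and B]{Hsi}. Let $\tau$ be the quadratic character of $\cK/\cF$ and $\cD_{\cK/\cF}$ the different. We call the pair $(\chi,\fl)$ \emph{admissible} if $\fl\nmid p$, $(p\fl,\fC\cD_{\cK/\cF})=1$,
\begin{itemize}
\item[(L)] $\chi_v\not\equiv1\pmod\fm$ for each prime $v$ of $\cF$ that is non-split in $\cK$ and not prime to $\fC$,
\end{itemize}
and one of the following two conditions holds:
\begin{itemize}
\item[(N)] $\chi$ is not residually self-dual, that is, the restriction of its $p$-adic avatar to $\A_\cF^\times$ is not congruent to $\tau$ times the Teichm\"uller character;
\item[(S)] $\chi|_{\A_\cF^\times}=\tau|\cdot|_{\A_\cF}$, the root number of $\chi$ is $+1$, the part of $\fC$ supported on $\cD_{\cK/\cF}$ is square-free, and $\fl$ splits in $\cK$.
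\end{itemize}
Our main result says that Washington's theorem holds on a set of positive density which does not depend on $\chi$ or $p$.

\begin{thmA}\label{T:A}
Let $S$ be a finite set of primes of $\cF$ unramified in $\cK$, containing a prime $\fl$ of degree one. There is a subset $\fY\subset\fX_S^-$, depending only on $(\cK,S,\fl)$, such that
\[\liminf_{T\to\infty}\frac{\#\{\nu\in\fY:\N\ff(\nu)\leq T\}}{\#\{\nu\in\fX_S^-:\N\ff(\nu)\leq T\}}>0\]
and the following holds. If $(\chi,\fl)$ is admissible and $p\fC$ is prime to $S$, then $L^\alg(\chi\nu)$ is a unit at $\fm$ for all but finitely many $\nu\in\fY$.
\end{thmA}

The other primes of $S$ may have any degree. Since $\fY$ is fixed, the conclusion holds simultaneously for finitely many $\chi$ and $p$. Theorem~\ref{T:A} is a consequence of the following uniform statement.

\begin{thmA}\label{T:B}
Let $\fl\mid\ell$ be a prime of degree one. There are constants $A=A(\cK,\fl)$ and $C=C(\cK,\fl,\Sigma,\fm,k,\kappa)$ with the following property. For every $\chi$ of infinity type $k\Sigma+\kappa(1-c)$ such that $(\chi,\fl)$ is admissible, and every $\nu\in\fX_{\{\fl\}}^-$ of conductor $\fl^n$ with
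\[\ell^n\geq C\,(\N\fC)^A,\]
the number $L^\alg(\chi\nu)$ is a unit at $\fm$.
\end{thmA}

For fixed $\chi$ this contains the finiteness asserted in \cite{Hid04a,Hsi} for admissible pairs. Finiteness for each $\chi$ would only produce a set of density zero in Theorem~\ref{T:A}. What is needed is the polynomial dependence on $\N\fC$.

These theorems fall short of what is expected. The proportion we get is small, whereas it should be one when no sign intervenes. It depends on ordering by conductor: in a $\Z_\ell^d$-tower with $d>1$, the set $\fY$ has density zero among characters of bounded order. We prove nothing for sets $S$ with no prime of degree one, or for the cyclotomic tower (on which see \cite{HY}).

We follow Hida in using Sinnott's trace argument. It turns the vanishing of one $L$-value into the vanishing of a function on a product of Hilbert modular varieties along a finite piece of a unipotent Hecke orbit. The new step is a zero estimate (Theorem~\ref{T:zero}). It says that a non-zero function of level and pole order at most $B$ cannot vanish on a piece of length $B^{O(1)}$, unless two coordinates are linked by an isogeny of degree $B^{O(1)}$. It plays the role that Ratner's theorem has in the work of Vatsal and Cornut \cite{Vat,CV}.

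The proof begins with a descending chain of zero loci, as in the zero estimates of transcendence theory \cite{Phi}. This yields a subvariety of small degree which is preserved by many Hecke operators. The comparison of degrees with Hecke correspondences goes back to work on the Andr\'e--Oort conjecture \cite{Edi,KY}, where it is combined with quantitative information on monodromy. We need no such information. If the stabilizer of the subvariety is compact, we can divide by it and reach a contradiction from the integrality of degrees. If it is not compact, the qualitative theorems of Zarhin \cite{Zar} and Chai \cite{Cha95} determine the subvariety.

The article is organized as follows. In \S\ref{S:1} and \S\ref{S:2} we fix notation and define degrees on Hilbert modular towers. In \S\ref{S:3} we study monodromy and Hecke orbits, and \S\ref{S:4} contains the zero estimate. In \S\ref{S:5} we recall Hsieh's Eisenstein series and follow its dependence on $\chi$. Theorems~\ref{T:B} and~\ref{T:A} are proved in \S\ref{S:6}. The density theorem of \cite{Hid04a} is not used.

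\section{Notation and definitions}\label{S:1}
\subsection{} We write $O$ and $R$ for the rings of integers of $\cF$ and $\cK$, $O^*$ for the inverse different of $\cF$, and $\N$ for the absolute norm of an ideal, or of the ideal of a finite idele. Superscripts such as $(p)$ and $(\fl)$ mean that those components are omitted. We put $\F=\bar\Z/\fm$ and $\mathscr L=O\oplus O^*$. The group $\GL_2$ acts on $\mathscr L\otimes\Q$ as in \cite[\S2.1]{Hsi}. References to \cite{Hsi} follow the numbering of its arXiv version of August 2012.

\subsection{} Throughout, $\fl\nmid p$ is a prime of degree one above $\ell$. Put
\[G=\SL_2(\Q_\ell),\qquad H_m=\{g\in\SL_2(\Z_\ell):g\equiv1\bmod\ell^m\},\qquad \bn(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix}.\]
Fix an integer $N_0\geq3$ prime to $p\ell$. A \emph{level} is an ideal $\fn\subset N_0O$ prime to $p\fl$. We write $U(\fn)\subset\GL_2(\A_{\cF,f}^{(p)})$ for the principal congruence subgroup of level $\fn$ relative to $\mathscr L$.

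The letter $C$ denotes a constant which may change from line to line. In \S\S\ref{S:2}--\ref{S:4} it depends only on $\cF$, $p$, $\fl$ and the number $h$ of factors. In \S\ref{S:5} and \S\ref{S:6} it depends only on $(\cK,\fl,\Sigma,\fm,k,\kappa)$.

\section{Hilbert modular varieties modulo $p$}\label{S:2}
\subsection{Moduli schemes}
Let $U\subset\GL_2(\A_{\cF,f}^{(p)})$ be an open subgroup of a conjugate of $U(N_0O)$. Let $\cX_U$ be the scheme over $\F_p$ which classifies quadruples $(A,\lambda,\eta U,j)$ up to prime-to-$p$ isogeny, where
\begin{itemize}
\item $A$ is an ordinary abelian scheme of dimension $d$ with real multiplication by $O$;
\item $\lambda$ is an $O$-linear prime-to-$p$ quasi-polarization;
\item $\eta:\mathscr L\otimes\A_f^{(p)}\simeq V^{(p)}(A)$ is $\cF$-linear;
\item $j:O^*\otimes\mu_p\hookrightarrow A$ is $O$-linear.
\end{itemize}
In contrast with \cite{Hsi}, we keep $\lambda$ itself and not only its class modulo totally positive scalars. Thus $\cX_U$ is an infinite disjoint union of the usual fine moduli schemes with Igusa level $p$. The group $\GL_2(\A_{\cF,f}^{(p)})$ acts on the system $(\cX_U)_U$ on the right through $\eta$. We use the following standard facts.
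\begin{enumerate}
\item If $U'$ is normal in $U$, then $\cX_{U'}\to\cX_U$ is an \'etale $U/U'$-torsor of smooth schemes.
\item The multiplier of $\eta$ with respect to the Weil pairing identifies the set of connected components of $\cX_U\otimes\F$ with $(\A_{\cF,f}^{(p)})^\times/\det U$. See \cite{Rap}, \cite[\S4]{DR} and \cite[\S4.2]{Hid04b}.
\item Each component has a normal projective compactification, namely the normalization in it of the minimal compactification \cite{Cha90}. On it the line bundle $\cL=(\det\underline\omega)^{p-1}$ is ample, and the Hasse invariant $\Ha$ is a section of $\cL$. The transition maps and the Hecke action extend to finite maps of these compactifications, respecting $\cL$ and $\Ha$.
\end{enumerate}

\subsection{Towers}
A \emph{tower of level $\fn$} is a connected component $X$ of
\[\varprojlim_{U_\fl}\cX_{U(\fn)^{(\fl)}U_\fl}\otimes\F.\]
By (1) and (2), $X$ is irreducible and stable under $G$. For every open compact $H\subset G$, it is a pro-\'etale $H$-torsor over a component $X/H$ of some $\cX_U\otimes\F$. For $x\in X(\F)$ we let $A_x$ be the member of the prime-to-$p$ isogeny class whose Tate module away from $p$ is $\eta(\mathscr L\otimes\widehat\Z^{(p)})$.

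Let $\bX=X_1\times\dots\times X_h$ be a product of towers of level $\fn$, and let $V\subset\bX$ be an irreducible closed subset. Open compact subgroups $H\subset G^h$ will always be products. The image $V_H$ of $V$ in $\bX/H$ is closed and irreducible, and its dimension $\dim V$ is independent of $H$. The set $V$ is an irreducible component of the preimage of $V_H$, and $H$ permutes these components transitively. Let
\[M(V)=\{g\in G^h:Vg=V\}.\]
This subgroup is closed, because $V=\bigcap_HVH$. Moreover
\begin{equation}\label{E:gal}
M(V)\cap H=\Gal(\F(V)/\F(V_H)).
\end{equation}
In other words, $M(V)\cap H$ is the geometric monodromy group of the $\fl$-adic Tate modules of the $h$ abelian varieties over the generic point of $V_H$.

\subsection{Degrees}
We write $\cL$ also for $\cL\boxtimes\dots\boxtimes\cL$. Let $\deg V_H$ be the $\cL$-degree of the closure of $V_H$ in the compactification of $\bX/H$. It is a positive integer. Put $\deg V=\deg V_{H_0^h}$. A function $\Phi$ on $\bX/H$ has \emph{pole order at most $a$} if $\Phi\cdot(\Ha\boxtimes\dots\boxtimes\Ha)^a$ extends to a section of $\cL^a$ on the compactification. By (3), this property is preserved by translation by $G^h$.

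\begin{lm}\label{L:deg}
\begin{enumerate}
\item If $H'\subset H$, then $\deg V_{H'}=[M(V)\cap H:M(V)\cap H']\deg V_H$.
\item If $V_I$ is the closure of the projection of $V$ to $\prod_{i\in I}X_i$, then $\deg V_I\leq\deg V$.
\item Let $Z\subset\bX/H_m^h$ be the common zero locus of a set of functions of pole order at most $a$, where $a\geq1$. The degrees of the irreducible components of $Z$ have sum at most $Ca^{hd}(\N\fn\cdot\ell^m)^{3h}$.
\end{enumerate}
\end{lm}
\begin{proof}
Part (1) is the projection formula together with \eqref{E:gal}.

For (2), write $\cL=\cL_I\otimes\cL_{I^c}$. Both factors are nef, so $\deg V$ is at least the intersection number of $\cL_I^{\dim V_I}\cL_{I^c}^{\dim V-\dim V_I}$ with the closure of $V_{H_0^h}$. That number is $\deg V_I$ times the degree of the generic fibre.

For (3), B\'ezout's inequality bounds the sum by $a^{hd}\deg(\bX/H_m^h)$. Each $X_i/H_m$ is a cover of degree at most $(\N\fn\cdot\ell^m)^3$ of a component of $\cX_{U(N_0O)}\otimes\F$. Up to rescaling $\lambda$ there are only finitely many such components.
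\end{proof}

The next lemma is the source of the polynomial bounds.

\begin{lm}\label{L:compact}
If $M(V)$ is compact, then $[M(V):M(V)\cap H_0^h]\leq\deg V$.
\end{lm}
\begin{proof}
Choose an open compact $H\supset M(V)$ and put $H'=H\cap H_0^h$. Then $M(V)\cap H'=M(V)\cap H_0^h$. Applying Lemma~\ref{L:deg}(1) twice, we find
\[\deg V=\deg V_{H'}=[M(V):M(V)\cap H_0^h]\deg V_H,\]
and $\deg V_H\geq1$.
\end{proof}

\subsection{Differential operators}
The Igusa structure trivializes the Hodge bundle. So a Hilbert modular form $E$ over $\F$ defines a function on $\cX_U\otimes\F$, which we also call $E$. Let $\theta^\kappa$ be Katz's differential operator \cite{Kat78}, which multiplies the $\beta$-th Fourier coefficient by $\beta^\kappa$. It is defined in terms of $(A,\lambda,j)$, so it commutes with $\GL_2(\A^{(p)}_{\cF,f})$. Rescaling $\lambda$ multiplies it by a non-zero constant.

\begin{lm}\label{L:theta}
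There is an integer $a\geq1$, depending only on $(\cF,p,k,\kappa)$, such that $\theta^\kappa E$ has pole order at most $a$ for every modular form $E$ over $\F$ of parallel weight $k$ and any prime-to-$p$ level.
\end{lm}
\begin{proof}
By the theory of theta operators modulo $p$ \cite{AG}, $\theta^\kappa E$ is the function attached to a holomorphic modular form $g$ whose weight $w$ depends only on $(k,\kappa)$. The partial Hasse invariants $h_\sigma$ have attached function $1$ and product $\Ha$. Their weights span a subgroup of finite index in the lattice of weights. Hence $(\theta^\kappa E)^b=g^b\prod_\sigma h_\sigma^{-c_\sigma}$ for integers $b\geq1$ and $c_\sigma$ depending only on $w$. Take $a\geq\max_\sigma(c_\sigma,1)$. Then $(\theta^\kappa E\cdot\Ha^a)^b$ is a holomorphic form of parallel weight, so it extends to the compactification. By normality $\theta^\kappa E\cdot\Ha^a$ extends as well.
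\end{proof}

\section{Monodromy and Hecke orbits}\label{S:3}
\subsection{} We use the following four results.
\begin{itemize}
\item[(Z)] Over a finitely generated field of characteristic $p$, the rational $\ell$-adic Tate modules of abelian varieties are semisimple, and $\Hom(A,A')\otimes\Q_\ell=\Hom_{\Gal}(V_\ell A,V_\ell A')$ (Zarhin \cite{Zar}).
\item[(C)] For a prime $\ell'\neq p$, the orbit of an ordinary point of a Hilbert modular variety under the Hecke correspondences of $\SL_2(\cF\otimes\Q_{\ell'})$ has Zariski closure of dimension $d$ (Chai \cite{Cha95}).
\item[(T)] A proper open subgroup of $\SL_2(\Q_\ell)$ is compact (Tits; see \cite{Pra}).
\item[(R)] For $h\geq2$, a Lie subalgebra of $\mathfrak{sl}_2(\Q_\ell)^h$ which surjects onto each pair of factors is the whole algebra (Ribet \cite[\S5.2]{Rib}).
\end{itemize}
Recall also that $\End_O(A)\otimes\Q$ is a CM quadratic extension of $\cF$ for every ordinary $A$ over $\F$ with real multiplication by $O$.

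\begin{lm}\label{L:point}
Let $X$ be a tower and $x\in X(\F)$. The image of $xG$ in $X/H_0$ is infinite. At most $4j+1$ classes $u\in\ell^{-j}\Z_\ell/\Z_\ell$ satisfy $\bn(u)\in M(\{x\})H_0$.
\end{lm}
\begin{proof}
The group $M(\{x\})$ embeds in $(\End_O(A_x)\otimes\Q)^\times$, so it is abelian. It meets every compact subgroup trivially, so it acts freely on the Bruhat--Tits tree. It is therefore trivial or generated by one hyperbolic element. Such a group has infinitely many orbits on $G/H_0$. It has at most $4j+1$ elements that move the base vertex by at most $2j$, and every element of $\bn(\ell^{-j}\Z_\ell)H_0$ moves it by at most $2j$.
\end{proof}

\begin{lm}\label{L:open}
If $V$ is an irreducible closed subset of positive dimension in a tower, then $M(V)$ is open in $G$.
\end{lm}
\begin{proof}
Let $A$ be the abelian variety over the generic point of $V_{H_0}$. By specialization, its geometric algebra of $O$-linear endomorphisms is $\cF$ or a CM field of degree $2d$. In the second case $A$ is geometrically isogenous to an abelian variety $A'$ over $\F$, by Grothendieck's theorem \cite{Oor}. Since $A'$ is ordinary, all its finite subgroup schemes over any algebraically closed field come from $\F$. So $A$ comes from $\F$, together with its additional structures. This contradicts $\dim V>0$.

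Hence the algebra is $\cF$. Descend $A$ to the function field of a model of $V_{H_0}$ over a finite field. By (Z), the Lie algebra of the Galois image acts absolutely irreducibly on $V_\fl A\simeq\Q_\ell^2$, so it contains $\mathfrak{sl}_2$. The geometric Galois group contains the commutator subgroup, so its image is open in $G$. The lemma follows from \eqref{E:gal}.
\end{proof}

\subsection{} We need the form of Chai's theorem that involves only the prime $\fl$.

\begin{prop}\label{P:dense}
For every point $x\in X(\F)$ of a tower, the orbit $xG$ is Zariski dense in $X$.
\end{prop}
\begin{proof}
Let $Y\subset X/H_0$ be the closure of the image of $xG$. It is stable under the Hecke correspondences at $\fl$, and $\dim Y>0$ by Lemma~\ref{L:point}. We must show that $\dim Y=d$. Put $K_x=\End_O(A_x)\otimes\Q$, and choose a prime $\ell'\nmid p\ell\,\N\fn$ which splits completely in $K_x$. By (C), it suffices to show that $Y$ is stable under the correspondences of $\SL_2(\cF_v)$ for each $v\mid\ell'$.

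Let $X^v\to X/H_0$ be the tower formed with $v$ in place of $\fl$. Lift $x$ to infinite level at $v$, and let $\Omega\subset X^v$ be the closure of the image of the $G$-orbit of this lift. Then $\Omega$ maps onto $Y$. Choose $\alpha\in K_x$ with $\alpha\bar\alpha=1$ which is a unit outside $v$ and is not a unit above $v$. After raising $\alpha$ to a power, it is a prime-to-$p$ self-isogeny which preserves $\lambda$, $j$ and the level structure outside $v\fl$. Its components $\alpha_\fl\in G$ and $\alpha_v\in\SL_2(\cF_v)$ then satisfy $x\alpha_\fl\alpha_v=x$. Hence $\Omega\alpha_v=\Omega$.

By Lemma~\ref{L:open} for $v$, the irreducible components of $\Omega$ of dimension $\dim Y$ have open stabilizers, and so they are finite in number. A power of $\alpha_v$ fixes one of them. Since $\alpha_v$ is hyperbolic, (T) shows that this component is stable under $\SL_2(\cF_v)$.

Let $Y'$ be the set of points of $Y$ whose $\SL_2(\cF_v)$-Hecke orbit lies in $Y$. It is closed and stable under the correspondences at $\fl$. We have shown that it contains an irreducible component of $Y$, hence a point of the image of $xG$. Therefore $Y'=Y$.
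\end{proof}

\subsection{} The subvarieties of a product of two towers with small monodromy come from isogenies of controlled degree.

\begin{prop}\label{P:isog}
Let $V\subset X_1\times X_2$ be an irreducible closed subset of a product of two towers of level $\fn$. Suppose that $V$ dominates both factors and that $M(V)$ is not open. Then for every $(x_1,x_2)\in V(\F)$ there is an $O$-linear isogeny $A_{x_1}\to A_{x_2}$ of degree at most $C(\N\fn\cdot\deg V)^3$.
\end{prop}
\begin{proof}
Put $W=V_{H_0^2}$, and let $A_1,A_2$ be the two abelian varieties over $\F(W)$. The Lie algebra $\mathfrak h$ of $M(V)$ is a proper subalgebra of $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ which surjects onto each factor. It is thus the graph of conjugation by an element of $\GL_2(\Q_\ell)$. So $\Hom_{\mathfrak h}(V_\fl A_1,V_\fl A_2)$ is a line spanned by an isomorphism.

Descend to the function field of a model of $W$ over a finite field. Its Galois group normalizes $\mathfrak h$, so it acts on this line by a character. The character has order at most two, because both Tate modules have cyclotomic determinant. By (Z), the geometric module $\mathfrak H=\Hom_O(A_1,A_2)$ is invertible over $O$, its non-zero elements are isogenies, and the Galois group acts on it through $\pm1$. Choose $\phi\in\mathfrak H$ with $O\phi=\fb\mathfrak H$ and $\N\fb\leq C$. The isogeny $\phi$ extends over the normalization of $W$ in its field of definition. It therefore specializes to an isogeny of the same degree at every point, and it remains to bound $\deg\phi$.

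Locally at each prime of $O$, a generator of $\mathfrak H$ does not kill the whole torsion subgroup at that prime. Hence $\phi$ has elementary divisors $\fb$ and $\fb\fa$ on the prime-to-$p$ Tate modules, for an ideal $\fa$ prime to $p$. Put $O_p=O\otimes\Z_p$. On the multiplicative and \'etale parts of the $p$-divisible groups, $\phi$ acts in suitable bases by $b\phi_m$ and $b\phi_e$, where $bO_p=\fb O_p$ and $\phi_m,\phi_e\in O_p$ are coprime. Thus
\begin{equation}\label{E:degphi}
\deg\phi=(\N\fb)^2\cdot\N\fa\cdot[O_p:\phi_mO_p]\cdot[O_p:\phi_eO_p].
\end{equation}

Let $y$ be a general closed point of $W$, so that $W$ is smooth at $y$ and $\phi$ is defined on the formal completion $\widehat W_y$. Serre--Tate theory \cite{Kat81} identifies the completion of the ambient product at $y$ with $\widehat{\mathbf G}_m\otimes(O_p\oplus O_p)$, and $\widehat W_y$ lies in the subgroup scheme $q_1^{b\phi_m}=q_2^{b\phi_e}$. The reduced part of this subgroup is the $d$-dimensional subtorus with cocharacter lattice $O_p\cdot(\phi_e,\phi_m)$. Since $\dim W\geq d$, the completion $\widehat W_y$ equals this subtorus. So the projections $W\to X_i/H_0$ are generically finite, with local degrees $[O_p:\phi_eO_p]$ and $[O_p:\phi_mO_p]$ at $y$. Their global degrees are at most $\deg V$, because the two factors of $\cL$ are nef. Hence each of the last two factors in \eqref{E:degphi} is at most $\deg V$.

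Finally, the prime-to-$p$ part of $\fb\cdot\ker\phi$ is a subgroup of $A_1$ isomorphic to $O/\fa$ and defined over $\F(W)$. There are at least $\N\fa$ such subgroups, and the special linear group of the prime-to-$p$ Tate module permutes them transitively. By fact (2) of \S\ref{S:2}, the monodromy group of $X_1/H_0$ has index at most $(\N\fn)^3$ in that group. Therefore
\[\N\fa\leq(\N\fn)^3\,[\F(W):\F(X_1/H_0)]\leq(\N\fn)^3\deg V.\qedhere\]
\end{proof}

\section{A zero estimate for unipotent orbits}\label{S:4}
Let $\bX=X_1\times\dots\times X_h$ be a product of towers of level $\fn$, on which $\bn(u)$ acts diagonally. Put
\[D=hd,\qquad c_0=D+6h+1,\qquad A_0=(4c_0)^D.\]

\begin{thm}\label{T:zero}
There is a constant $B_0=B_0(\cF,p,\fl,h)$ with the following property. Let $\Phi$ be a non-zero function on $\bX/H_m^h$ of pole order at most $a$, where $a\geq1$, and let
\[B\geq\max(B_0,\,a,\,\N\fn,\,\ell^m).\]
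Suppose that $x=(x_1,\dots,x_h)\in\bX(\F)$ satisfies
\[\Phi(x\,\bn(u))=0\quad\text{for all $u\in\Q_\ell$ with $|u|\leq B^{A_0}$}.\]
Then there are indices $i\neq i'$, an element $u$ with $|u|\leq B^{A_0}$, and an $O$-linear isogeny $A_{x_i\bn(u)}\to A_{x_{i'}\bn(u)}$ of degree at most $B^{A_0}$.
\end{thm}

\begin{proof}
Let $\Xi=\{x\bn(u):|u|\leq B^{A_0}\}$.

\emph{Step 1: a subvariety of small degree with many symmetries.} For $j\geq0$ put
\[Z_j=\{y\in\bX:\Phi(y\bn(u))=0\text{ for all }u\in\ell^{-j}\Z_\ell\},\qquad P_j=(B\ell^j)^{c_0}.\]
These are proper closed subsets of $\bX$ which decrease with $j$, and $Z_j$ is stable under $\bn(\ell^{-j}\Z_\ell)$. The functions defining $Z_j$ are invariant under $H_{m+2j}^h$ and have pole order at most $a$. By Lemma~\ref{L:deg}(3), if $B_0$ is large then $Z_j/H_{m+2j}^h$ has at most $P_j$ irreducible components, each of degree at most $P_j$.

Put $j_0=0$, and let $j_{s+1}$ be the least integer with $\ell^{j_{s+1}}\geq P_{j_s}^3$. Taking $B_0\geq\ell$, we have $B\ell^{j_{s+1}}\leq(B\ell^{j_s})^{4c_0}$, so that
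\begin{equation}\label{E:growth}
B\ell^{j_s}\leq B^{(4c_0)^s}.
\end{equation}
Hence, for $s\leq D$, the set $\Xi$ is stable under $\bn(\ell^{-j_s}\Z_\ell)$ and contained in $Z_{j_s}$. Let $\delta_s$ be the largest dimension of an irreducible component of $Z_{j_s}$ that meets $\Xi$. Then
\[D-1\geq\delta_0\geq\delta_1\geq\dots\geq\delta_D\geq0,\]
so $\delta_s=\delta_{s+1}$ for some $s<D$. Write $j=j_s$ and $j'=j_{s+1}$.

Let $V$ be a component of $Z_{j'}$ of dimension $\delta_s$ that meets $\Xi$. For each $u\in\ell^{-j'}\Z_\ell$, the translate $V\bn(u)$ lies in $Z_j$, meets $\Xi$ and has dimension $\delta_s$. It is therefore a component of $Z_j$. So these translates have degree at most $P_j$, and they have at most $P_j$ distinct images in $\bX/H_0^h$. Two translates with the same image differ by an element of $H_0^h$. Let $u$ run over representatives of $\ell^{-j'}\Z_\ell/\Z_\ell$ and apply the pigeonhole principle. After replacing $V$ by a translate, we obtain
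\begin{equation}\label{E:many}
\deg V\leq P_j,\qquad \#\{u\in\ell^{-j'}\Z_\ell/\Z_\ell:\bn(u)\in M(V)H_0^h\}\geq\ell^{j'}/P_j.
\end{equation}
If $B_0$ is large, then
\begin{equation}\label{E:large}
\ell^{j'}/P_j\geq\ell^{2j'/3}>\max(P_j,\,4j'+1).
\end{equation}

\emph{Step 2: identification of the subvariety.} Since $V\neq\bX$, there is a minimal non-empty set $I\subset\{1,\dots,h\}$ such that $V_I\neq\prod_{i\in I}X_i$. Put $M=M(V_I)$. This group contains the projection of $M(V)$. By Lemma~\ref{L:deg}(2), both inequalities of \eqref{E:many} hold for $V_I$. The cosets $\bn(u)H_0^I$ are distinct for distinct classes $u$, so
\[[M:M\cap H_0^I]>P_j\geq\deg V_I.\]
By Lemma~\ref{L:compact}, $M$ is not compact.

We claim that $M$ is not open. Suppose it is. Its projection to some factor $i$ is non-compact and open, hence equal to $G$ by (T). The intersection of $M$ with the $i$-th factor is then an open normal subgroup of $G$, so it is $G$. By Proposition~\ref{P:dense}, $V_I=X_i\times V_{I\setminus\{i\}}$. By the minimality of $I$ this is the whole product, a contradiction.

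If $\#I=1$, then $V_I$ is not a point, by \eqref{E:many}, \eqref{E:large} and Lemma~\ref{L:point}. So $M$ would be open by Lemma~\ref{L:open}. If $\#I\geq3$, then $V_I$ dominates every product of two factors. Its monodromy group then has open image in every pair of factors, and $M$ would be open by (R).

Therefore $I=\{i,i'\}$ has two elements, and $V_I$ satisfies the hypotheses of Proposition~\ref{P:isog}. It contains the projection of a point $x\bn(u)\in\Xi$. We obtain an isogeny $A_{x_i\bn(u)}\to A_{x_{i'}\bn(u)}$ of degree at most
\[C(\N\fn)^3P_j^3\leq B^4P_j^3\leq(B\ell^j)^{4c_0}\leq B^{A_0},\]
where the last inequality is \eqref{E:growth}.
\end{proof}

\section{Eisenstein series and CM points}\label{S:5}
From now on $(\chi,\fl)$ is admissible.

\subsection{Ring class groups}
Put $R_n=O+\fl^nR$ and
\[Cl=\A_{\cK,f}^\times\big/\cK^\times\A_{\cF,f}^\times(\widehat R^{(\fl)})^\times.\]
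Let $\cT_n\subset Cl$ be the image of $R_{n,\fl}^\times$, and put $Cl_n=Cl/\cT_n$. The torsion subgroup $\Delta$ of $Cl$ is finite, and $Cl/\Delta=\Gamma^-_{\{\fl\}}\simeq\Z_\ell$. There is an integer $n_0$ such that $\cT_n\simeq\Z_\ell$ and $\cT_{n+1}=\cT_n^\ell$ for all $n\geq n_0$.

Let $\mathbf D$ be the product of the groups $\cK_v^\times$ over the primes $v$ ramified in $\cK/\cF$. Its image $\Delta^\alg$ in $Cl$ is killed by $2$. Let $e$ be the exponent of $\Delta$, and put $h=[\Delta:\Delta^\alg]$.

\begin{lm}\label{L:dioph}
Let $s\in\A_{\cK,f}^\times\cap\widehat R_n$ have class in $\Delta$, and suppose that $s\notin\A_{\cF,f}^\times(\widehat R^{(\fl)})^\times\mathbf D$. Then $\ell^{2n}\leq C(\N s)^e$.
\end{lm}
\begin{proof}
Write $s^e=\gamma zw$ with $\gamma\in\cK^\times$, $z\in\A_{\cF,f}^\times$ and $w\in(\widehat R^{(\fl)})^\times$. Put $\xi=\gamma/\bar\gamma$, so that $\xi\bar s^e=s^e\bar w/w$. Then $(\xi-1)\bar s^e$ lies in $\widehat R$. Its component at $\fl$ lies in $\ell^nR_\fl$, because $s_\fl\equiv\bar s_\fl\pmod{\ell^n}$. All complex absolute values of $\xi$ equal $1$. If $\xi\neq1$, taking norms therefore gives $\ell^{2n}\leq4^d(\N s)^e$.

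Suppose that $\xi=1$. Then $s/\bar s$ is a unit at every prime. The hypothesis on $s$ now forces $s_\fl\notin\cF_\fl^\times$. So $\zeta=s_\fl/\bar s_\fl$ is an $e$-th root of unity in $\cK_\fl$ which has norm one and differs from $1$. Thus $\zeta-1$ belongs to a fixed finite subset of $\cK_\fl^\times$. Since $(\zeta-1)\bar s_\fl\in\ell^nR_\fl$, we get $\ell^{2n}\leq C\,\N s$.
\end{proof}

\subsection{CM points}
Choose a prime $\fq$ of $\cK$ above a rational prime which splits completely in $\cK$ and does not divide $p\ell\,\N\fC$. By Chebotarev's theorem we may take $\N\fq\leq C\,\N\fC$. We apply the constructions of \cite[\S3, \S4]{Hsi} with $\fq$ as the auxiliary ideal $\mathfrak S$. Put
\[\fn=N_0\,\N_{\cK/\cF}(\fC\fq\cD_{\cK/\cF})^2,\qquad\text{so that}\quad\N\fn\leq C(\N\fC)^4.\]
The ideal $\fn$ may be divisible by primes above $\ell$ other than $\fl$. This does not affect the computations of \cite{Hsi}, which are local and use only $(\fl,\fC)=1$.

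Let $\vartheta$, $\rho$ and $\varsigma^{(n)}$ be as in \cite[\S3.1, \S3.2]{Hsi}. For $t\in(\A_{\cK,f}^{(p)})^\times$, the complex point $(\vartheta,\rho(t)\varsigma_f^{(n)})$ reduces to an $\F$-point
\[x_n(t)=(A_\Sigma,\ \lambda_\vartheta,\ \eta_0\circ\rho(t)\varsigma^{(n)},\ j_0)\]
of $\varprojlim_U\cX_U$. Here $A_\Sigma$ is the reduction of $\C^\Sigma/R$, which is ordinary by (ord). Only the level structure depends on $t$ and $n$. It carries $\mathscr L\otimes\widehat\Z^{(p)}$ to $\bar t\widehat R_n^{(p)}$. It follows that an $O$-linear isogeny $A_{x_n(t)}\to A_{x_n(t')}$ is an element $\alpha\in\cK^\times$ such that
\begin{equation}\label{E:isog}
s=\bar\alpha\,t/t'\in\widehat R_n,\qquad\text{and its degree is }\N s.
\end{equation}

Write $R_\fl=\Z_\ell\oplus\Z_\ell\boldsymbol\theta$. At $\fl$ we take $\ell$ as uniformizer and $1$ as generator of the different. Then $\varsigma_\fl^{(n)}$ corresponds to the basis $\{-1,-\ell^n\boldsymbol\theta\}$ of $R_{n,\fl}$. For $u\in\ell^{-j}\Z_\ell$ with $2j<n$, put $y_u=1+u\ell^n\boldsymbol\theta\in R_\fl^\times$. The matrix of multiplication by $y_u$ in this basis is
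\[(\varsigma_\fl^{(n)})^{-1}\rho(y_u)\varsigma_\fl^{(n)}=\begin{pmatrix}1&u\\-u\ell^{2n}\boldsymbol\theta\bar{\boldsymbol\theta}&1+u\ell^n(\boldsymbol\theta+\bar{\boldsymbol\theta})\end{pmatrix}.\]
Hence
\begin{equation}\label{E:unip}
x_n(ty_u)=x_n(t)\,\bn(u)\,g_u\qquad\text{with }g_u\in\GL_2(\Z_\ell),\ g_u\equiv1\pmod{\ell^{n-2j}}.
\end{equation}

\subsection{The Eisenstein series}
Let $E$ be the holomorphic Eisenstein series $\mathbb E_\chi^h$ of parallel weight $k$ defined in \cite[\S4.4]{Hsi}, and let $\cE$ be the reduction of $\theta^\kappa E$ modulo $\fm$. Let $W_\beta(g)$ be the $\beta$-th Fourier coefficient of $E$ at $g\in\GL_2(\A_{\cF,f})$.

\begin{prop}\label{P:ES}
\begin{enumerate}
\item $E$ is $p$-integral, and invariant under $U(\fn)^{(\fl)}$ and the upper triangular Iwahori subgroup at $\fl$.
\item There is a number field $L$ of degree at most $C(\N\fC)^5$ which contains the values of $\chi$ on finite ideles, the roots of unity of order $\ell^2\N\fn$, and the Fourier coefficients of $E$ at a cusp on each component.
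\item The function $\varphi_n(t)=\chi(t)\cE(x_n(t))$ factors through $Cl_n/\Delta^\alg$. If $\nu\in\fX^-_{\{\fl\}}$ has conductor $\fl^n$ with $n\geq1$, then
\[\mathcal S(\nu)=\sum_{t\in Cl_n}\nu(t)\varphi_n(t)\]
is the reduction of a unit multiple of $\big(1-\chi\nu(\varpi_\fq)^{-1}\N\fq^{-1}\big)L^\alg(\chi\nu)$.
\item Let $u_0\in\Z_\ell^\times$, $r\geq1$ and $n\geq0$. There are a $p$-unit $\beta\in\cF$ and a finite idele $\bc$ of $\cF$, trivial at $p$, such that $g=\mathrm{diag}(1,\bc^{-1})$ satisfies
\[\beta\bc_\fl\equiv u_0\pmod{\ell^r},\qquad\tau(\det g)=\tau(\det\varsigma_f^{(n)}),\qquad W_\beta(g)\not\equiv0\pmod\fm.\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) Integrality and the level at $\fl$ are in \cite[Propositions 4.7, 4.8]{Hsi}. We check the level at the primes $v$ below $\fC\fq\cD_{\cK/\cF}$. Let $b$ be the largest exponent in $\fC\fq$ of a prime above $v$. If $v$ splits, the local section comes from a Schwartz function which is supported in $\varpi_v^{-b}\mathscr L_v$ and invariant under $\varpi_v^b\mathscr L_v$. It is thus fixed by matrices congruent to $1$ modulo $\varpi_v^{2b}$. If $v$ does not split, then by \cite[(4.13)]{Hsi} the value of the section at $g$ is determined by $|\det g|$, $|z|$ and $\chi_v(z)$, where $z\in\cK_v^\times$ corresponds to the bottom row of $g\varsigma_v^{-1}$. Right translation by a matrix congruent to $1$ modulo $\varpi_v^{b+1}$ multiplies $z$ by a unit in $1+\varpi_v^bR_v$. In both cases the exponent of $v$ in $\fn$ suffices.

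(2) On $\cK^\times\widehat R^\times$, the character $\chi$ takes values in the field generated by the conjugates of $\cK$ and the roots of unity of order $\#(R/\fC)^\times$. This subgroup has bounded index, so the field of values of $\chi$ has degree at most $C\,\N\fC$. The cusps in \cite[Proposition 4.7]{Hsi} meet every component, up to rescaling $\lambda$. By the local formulas \cite[(4.7), (4.10), (4.12), Lemma 4.1]{Hsi}, the coefficients there lie in the field generated by the values of $\chi$ and the roots of unity of order $\N\fn$.

(3) This is \cite[Proposition 4.8, (5.1)--(5.3), Proposition 5.1]{Hsi}. The remaining factors in that formula are units by (unr) and the choice of $\vartheta$.

(4) Hsieh verifies the following statement, his condition $(\mathrm H')$, in the proofs of \cite[Proposition 6.3, Corollary 6.5]{Hsi} in case (N) and of \cite[Proposition 6.7, Theorem 6.8]{Hsi} in case (S). For every non-zero $u\in\Z_\ell$ and every $r'\geq1$, there are a $p$-unit $\beta\equiv u\pmod{\ell^{r'}}$ and a finite idele $\bc'$, trivial at the primes below $p\fl\fC\fq\cD_{\cK/\cF}$, such that $W_\beta(\mathrm{diag}(1,\bc'^{-1}))$ is a unit. Moreover the ideal of $\bc'\det\varsigma_f^{(0)}$ is a norm from $\cK$. This verification does not involve the density of CM points.

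By \cite[(3.1)]{Hsi}, $\det\varsigma_v=1$ at the ramified primes, so $\tau(\bc')=\tau(\det\varsigma_f^{(0)})$. Also $\tau(\det\varsigma_f^{(n)})=\tau(\fl)^n\tau(\det\varsigma_f^{(0)})$. Put $\epsilon=1$ if $\fl$ is inert and $n$ is odd, and $\epsilon=0$ otherwise. Apply $(\mathrm H')$ with $u=\ell^\epsilon u_0$ and $r'=r+\epsilon$. Let $\bc$ be obtained from $\bc'$ by setting $\bc_\fl=\ell^{-\epsilon}$. By \cite[(4.12)]{Hsi}, this changes the Fourier coefficient only by the unit $|\bc_\fl|$.
\end{proof}

\subsection{Frobenius}
The variety $A_\Sigma$, with its endomorphisms, polarizations and Igusa structures of level $p$, is defined over a finite field independent of $\chi$. Let $\F_Q$ be the compositum of this field with the residue fields at $\fm$ of $L$ and of the Galois closure of $\cK$. Let $\ell^r$ be the exact power of $\ell$ dividing $Q-1$. We have $r\geq2$, and
\begin{equation}\label{E:r}
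\ell^r\leq C\,[\F_Q:\F_p]\leq C(\N\fC)^5.
\end{equation}

\begin{lm}\label{L:frob}
If $\mathcal S(\nu)=0$, then $\mathcal S(\nu^b)=0$ for every integer $b\equiv1\pmod{\ell^r}$.
\end{lm}
\begin{proof}
By Proposition~\ref{P:ES}(2) and the $q$-expansion principle, $\cE$ is defined over $\F_Q$. The $Q$-power Frobenius acts on $x_n(t)$ by composing the level structure with the Frobenius endomorphism of $A_\Sigma$, which is an element of $\cK^\times$. So it sends $x_n(t)$ to $x_n(t_0t)$, for an idele $t_0$ independent of $t$. Hence $\varphi_n(t)^Q=\chi(t_0)^{-1}\varphi_n(t_0t)$, and $\mathcal S(\nu)^Q$ is a non-zero multiple of $\mathcal S(\nu^Q)$. The powers of $Q$ are dense in $1+\ell^r\Z_\ell$.
\end{proof}

\section{Non-vanishing of Hecke $L$-values modulo $p$}\label{S:6}
\subsection{Proof of Theorem~\ref{T:B}}
Put $m=2r+1$, and take $a$ from Lemma~\ref{L:theta}. By \eqref{E:r} we may choose
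\[B=C(\N\fC)^{10}\geq\max(B_0,\,a,\,\N\fn,\,\ell^{m+n_0}),\]
with $B$ larger than the constant of Lemma~\ref{L:dioph}. Let $\nu$ have conductor $\fl^n$ with
\begin{equation}\label{E:n}
\ell^n\geq B^{(e+2)A_0+2}.
\end{equation}
We show that $L^\alg(\chi\nu)$ is a unit. Since $e$ and $A_0$ depend only on $(\cK,\fl)$, this proves the theorem.

The kernel of $\nu$ on $Cl$ is $\Delta\times\cT_n$, and the kernel of $\nu^{\ell^r}$ is $\Delta\times\cT_{n-r}$. We first check that the Euler factor at $\fq$ in Proposition~\ref{P:ES}(3) is a unit. If it is not, then $\nu(\varpi_\fq)$ reduces into $\F_Q$, so $\nu^{\ell^r}(\varpi_\fq)=1$. Then $s=\varpi_\fq y$ has class in $\Delta$ for some $y\in R_{n-r,\fl}^\times$. As $\fq$ is split, Lemma~\ref{L:dioph} gives $\ell^{2(n-r)}\leq C(\N\fq)^e\leq B^{e+1}$, contrary to \eqref{E:n}.

It remains to show that $\mathcal S(\nu)\neq0$. Suppose that $\mathcal S(\nu)=0$. By Lemma~\ref{L:frob}, $\mathcal S$ vanishes on the coset $\nu\langle\nu^{\ell^r}\rangle$. The group $\langle\nu^{\ell^r}\rangle$ has order prime to $p$, so orthogonality of characters gives
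\begin{equation}\label{E:trace}
\sum_{\delta\in\Delta}\ \sum_{y\in\cT_{n-r}/\cT_n}\nu(y)\varphi_n(t\delta y)=0\qquad\text{for all }t.
\end{equation}
The map $u\mapsto y_u$ is an isomorphism $\ell^{-r}\Z_\ell/\Z_\ell\simeq\cT_{n-r}/\cT_n$. Hence $\nu(y_u)=\psi_\fl(-u_0u)$ for some $u_0\in\Z_\ell^\times$, where $\psi$ is the additive character used for Fourier expansions. Define
\[f(x)=\sum_{u\in\ell^{-r}\Z_\ell/\Z_\ell}\psi_\fl(-u_0u)\,\cE(x\,\bn(u)).\]
This function has pole order at most $a$. It is invariant under $U(\fn)^{(\fl)}$ and the principal congruence subgroup of level $\ell^m$ in $\GL_2(\Z_\ell)$.

Choose representatives $t_1=1,t_2,\dots,t_h\in(\A_{\cK,f}^{(p)})^\times$ of $\Delta/\Delta^\alg$. The order of $\Delta^\alg$ is a power of $2$, and $\chi$ is unramified at $\fl$. So \eqref{E:trace} and \eqref{E:unip} give
\begin{equation}\label{E:rel}
\sum_{i=1}^h\chi(t_i)f(x_n(tt_i))=0\qquad\text{for all }t\in(\A_{\cK,f}^{(p)})^\times.
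\end{equation}

Fix $t$. Let $X_i$ be the tower of level $\fn$ through $x_i=x_n(tt_i)$, and define a function on $X_1\times\dots\times X_h$ by
\[\Phi(z_1,\dots,z_h)=\sum_i\chi(t_i)f(z_i).\]
Let $|u|\leq B^{A_0}$. By \eqref{E:n}, the matrix $g_u$ in \eqref{E:unip} is congruent to $1$ modulo $\ell^m$. Applying \eqref{E:rel} to $ty_u$, we get $\Phi(x_1\bn(u),\dots,x_h\bn(u))=0$.

Suppose that $\Phi\neq0$. Theorem~\ref{T:zero} gives $i\neq i'$, $u$, and an isogeny of degree at most $B^{A_0}$ from $A_{x_n(tt_iy_u)}$ to $A_{x_n(tt_{i'}y_u)}$. By \eqref{E:isog} there is an idele $s\in\widehat R_n$ with $\N s\leq B^{A_0}$ in the class of $t_i/t_{i'}$. This class lies in $\Delta\setminus\Delta^\alg$. Lemma~\ref{L:dioph} yields $\ell^{2n}\leq B^{eA_0+1}$, contrary to \eqref{E:n}.

Therefore $\Phi=0$, and so $f$ is constant on $X_1$. The group $\bn(\ell^{-r}\Z_\ell)$ acts on $f$ by a non-trivial character, so the constant is zero. As $t$ was arbitrary, $f$ vanishes on every connected component that contains a point $x_n(t)$. It also vanishes on the components obtained from these by rescaling $\lambda$.

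Now take $\beta$ and $g$ from Proposition~\ref{P:ES}(4). By class field theory, $\det g/\det\varsigma_f^{(n)}$ is the product of a totally positive element of $\cF$ and the norm of a finite idele of $\cK$. We may take both to be units at $p$. The multiplier at the cusp $g$ is $\det g$, and the multiplier at $x_n(t)$ is $t\bar t\det\varsigma^{(n)}_f$. By fact (2) of \S\ref{S:2}, the cusp $g$ lies on a component on which $f$ vanishes. On the other hand $W_\beta(g\,\bn(u))=\psi_\fl(\beta\bc_\fl u)W_\beta(g)$. So the $\beta$-th coefficient of $f$ at this cusp is the reduction of the unit $\ell^r\beta^\kappa W_\beta(g)$. This contradiction completes the proof.\qed

\subsection{Proof of Theorem~\ref{T:A}}
Let $A$ be as in Theorem~\ref{T:B}. For $\nu\in\fX_S^-$ write $\ff(\nu)=\fl^n\ff'$, where $\ff'=\prod_{v\neq\fl}v^{n_v}$. Define
\[\fY=\{\nu\in\fX_S^-:\text{every $n_v$ with $v\neq\fl$ is even, and }\ell^n\geq(\N\ff')^{2A+1}\}.\]

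We first estimate the density. The map $\prod_{v\in S}R_v^\times/O_v^\times\to\Gamma_S^-$ has finite kernel and cokernel. Hence at most a constant times $\N\ff$ characters have conductor $\ff$. Once all exponents of $\ff$ exceed a fixed bound, their number is exactly $c_S\N\ff$ for a constant $c_S>0$. Put $b=\#S-1$. There are $O((\log T)^b)$ ideals $\ff'$ of norm at most $T$. Summing over $n$, each of them contributes $O(T)$ characters with $\N\ff(\nu)\leq T$. The denominator in Theorem~\ref{T:A} is thus $O(T(\log T)^b)$.

For the numerator, consider the ideals $\ff'$ with even exponents beyond the fixed bound and $\N\ff'\leq T^{1/(2A+3)}$. There are $\gg(\log T)^b$ of them. For each, let $n$ be largest with $\ell^n\N\ff'\leq T$. If $T$ is large, then $\ell^n\geq(\N\ff')^{2A+1}$, and there are $\gg T$ characters of conductor $\fl^n\ff'$. So $\fY$ has positive lower density.

Now let $(\chi,\fl)$ be admissible with $p\fC$ prime to $S$, and let $\nu\in\fY$. The inertia group at $\fl$ in $\Gamma_S^-$ is isomorphic to $\Z_\ell$ and injects into $\Gamma_{\{\fl\}}^-$. Extending the restriction of $\nu$ to this inertia group, we write $\nu=\nu'\nu_1$. Here $\nu_1\in\fX_{\{\fl\}}^-$ has conductor $\fl^n$, and $\nu'\in\fX_S^-$ has conductor $\ff'$.

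We check that $(\chi\nu',\fl)$ is admissible. The character $\nu'$ is trivial on $\A_\cF^\times$, so condition (N) and self-duality are preserved. At a non-split $v\notin S$, the group $\cK_v^\times$ has finite image in the torsion-free group $\Gamma_S^-$, so $\nu'_v=1$. At an inert $v\mid\ff'$ we have $n_v\geq2$. So $\chi_v\nu'_v$ is non-trivial on $1+vR_v$, a group of pro-order prime to $p$. This gives (L), and the part of the conductor supported on $\cD_{\cK/\cF}$ is unchanged.

In case (S) we must also compare root numbers. By \cite[Lemma 6.6]{Hsi}, twisting by $\nu'$ multiplies the local root number by $\nu'_v(2\vartheta)$ at a split prime and by $(-1)^{n_v}\nu'_v(2\vartheta)$ at an inert prime dividing $\ff'$. At all other places $\nu'_v$ is trivial. The $n_v$ are even and $\nu'$ is trivial on $\cK^\times$, so the product of these factors is $1$.

The conductor of $\chi\nu'$ has norm $\N\fC\cdot(\N\ff')^2$. By the definition of $\fY$,
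\[\ell^n\geq\ell^{n/(2A+1)}(\N\ff')^{2A}.\]
So Theorem~\ref{T:B} applies to $\chi\nu'$ and $\nu_1$ as soon as $\ell^{n/(2A+1)}\geq C(\N\fC)^A$. Only finitely many $\nu\in\fY$ fail this inequality.\qed

\end{document}
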